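\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Op}{Op}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\p}{\mathbf p}
\newcommand{\sym}{\mathrm{sym}}

\title{The Quantum Variance of Randomly Perturbed Hyperbolic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the fluctuations of the matrix elements of Laplace eigenfunctions of frequency $T$ on any compact hyperbolic surface, after a random conformal change of the metric of size about $T^{-1/2}$. They are Gaussian, and their variance is the classical variance of the hyperbolic geodesic flow. This is the conjecture of Feingold and Peres and of Eckhardt et al.\ for these Laplacians. Quantum unique ergodicity holds for them at the optimal rate.
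\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a torsion free cocompact lattice in $PSL(2,\mathbb R)$. Let $X=\Gamma\backslash\mathbb H$ have hyperbolic metric $g$, area $|X|$, Laplacian $\Delta\ge0$ and unit tangent bundle $SX=\Gamma\backslash PSL(2,\mathbb R)$. An observable is a real function $\psi\in C^\infty(SX)$ of mean zero. We fix a self-adjoint classical pseudodifferential operator $\Op(\psi)$ of order $0$ with principal symbol $\psi$. For real normalized eigenfunctions $\phi_j$ with eigenvalues $\frac14+t_j^2$, put
\begin{equation}\label{omega}
\omega_j(\psi)=\langle\Op(\psi)\phi_j,\phi_j\rangle .
\end{equation}
The QUE conjecture of Rudnick and Sarnak \cite{RS} says that $\omega_j(\psi)\to0$.

A much finer prediction is due to Feingold and Peres \cite{FP} and to Eckhardt et al.\ \cite{EFK}. Let $\Phi_t$ be the geodesic flow and $d\mu$ the Liouville probability measure. The classical variance is
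\[
V(\psi_1,\psi_2)=\int_{-\infty}^\infty\int_{SX}(\psi_1\circ\Phi_t)\,\psi_2\,d\mu\,dt .
\]
Real eigenfunctions only see the part $\psi^\sym(x,e)=\frac12(\psi(x,e)+\psi(x,-e))$ of an observable, so we set $V^\sym(\psi_1,\psi_2)=V(\psi_1^\sym,\psi_2^\sym)$. The prediction is that, for a generic chaotic system, the numbers $\sqrt{t_j}\,\omega_j(\psi)$ are Gaussian with variance $2V^\sym(\psi,\psi)/|X|$. In particular $\sum_{t_j\le T}\omega_j(\psi)^2$ should have order $T$.

The general bound for this sum is Zelditch's $O(T^2/\log T)$ \cite{Ze}. Asymptotics are known for arithmetic surfaces. Building on \cite{LS} and \cite{Zh}, Sarnak and Zhao \cite{SZ} treated the modular surface, and Nelson \cite{Ne} treated compact quaternionic quotients. The order is indeed $T$, but the constant is not the predicted one: on each irreducible representation $\pi$ it contains the factor $L(\frac12,\pi)$. For these surfaces the individual bound $\omega_j(\psi)\ll t_j^{-1/2+\epsilon}$ is tied to the Lindel\"of hypothesis.

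We prove the prediction for small random perturbations of an arbitrary $X$. Let $u_k$ be a real orthonormal eigenbasis of $\Delta$ with eigenvalues $\frac14+s_k^2$. Fix a nonzero real $f\in C_c^\infty((1,2))$ and take independent standard Gaussians $\xi_k$. Set
\begin{equation}\label{model}
Q=T^{1-\delta},\qquad u=\frac1Q\sum_k f(s_k/Q)\,\xi_ku_k,\qquad g_T=(1+T^{-\alpha}u)\,g .
\end{equation}
Thus $u$ is a random wave of unit size and frequency $Q$. From now on $\phi_j$ is a real orthogonal eigenbasis for the Laplacian of $g_T$, with eigenvalues $\frac14+t_j^2$. The normalization of $\phi_j$ and the inner product in \eqref{omega} are those of $g$. We assume that
\begin{equation}\label{range}
0<\delta<\delta_0,\qquad |\alpha-\tfrac12|<\delta/2,
\end{equation}
where $\delta_0>0$ is a sufficiently small absolute constant.

\begin{theorem}\label{T1}
For all $\epsilon,B>0$, with probability $1-O(T^{-B})$,
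\[
|\omega_j(\psi)|\le T^{-1/2+\epsilon}\qquad\text{for every } t_j\in[T,2T].
\]
\end{theorem}

Our main result gives the law of the fluctuations, even in windows that contain only $T^\epsilon$ eigenvalues.

\begin{theorem}\label{T2}
Let $\epsilon>0$ and let $I_T\subset[T,2T]$ be intervals of length at least $T^{-1+\epsilon}$. For every integer $p\ge1$, as $T\to\infty$,
\[
\frac1{\#\{t_j\in I_T\}}\sum_{t_j\in I_T}\big(\sqrt{t_j}\,\omega_j(\psi)\big)^p
\]
converges in probability to the $p$-th moment of the centered Gaussian of variance $2V^\sym(\psi,\psi)/|X|$. Hence the empirical distribution of the $\sqrt{t_j}\,\omega_j(\psi)$ converges in probability to this Gaussian.
\end{theorem}

\begin{remark}
The metric $g_T$ depends on $T$. It tends to $g$ uniformly but not in $C^1$, and it is not negatively curved. We do not prove the conjecture for a fixed metric.
\end{remark}

\begin{remark}
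A wave of frequency $T$ is scattered by $u$ at a rate $\kappa\asymp T^{1+\delta-2\alpha}$, each time through an angle of about $T^{-\delta}$. Condition \eqref{range} says that $\kappa\to\infty$ and $\kappa T^{-2\delta}\to0$. So phases are randomized at once, while directions are hardly changed in bounded time. This is why $V$ is the variance of the unperturbed flow.
\end{remark}

Taking $p=2$ on short intervals and polarizing gives the quantum variance.

\begin{corollary}
In probability,
\[
\lim_{T\to\infty}\frac1T\sum_{T\le t_j\le2T}\omega_j(\psi_1)\omega_j(\psi_2)=\frac1\pi V^\sym(\psi_1,\psi_2).
\]
\end{corollary}

This applies to arithmetic $X$ as well, so the perturbation removes the factor $L(\frac12,\pi)$.

Analogues of both theorems are known for Wigner matrices and their deformations \cite{CES1,CES2,BL,CEHK}, and Shou \cite{Sh} has studied the fluctuations for random eigenbases of Walsh-quantized baker's maps. Frequency dependent random perturbations in negative curvature have been used to study propagated states \cite{ER,IV} and smoothed eigenvalue counts \cite{Mo}. For the lattice Anderson model at weak disorder, Black, Drogin and Hern\'andez \cite{BDH} obtained diffusion from self-consistent equations. Yang and Yin \cite{YY} obtained QUE and GOE statistics for that model on tori of dimension at least three. We know of no earlier proof of the Gaussian law with the classical variance for the Laplacian of a surface.

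Here is the plan of the proof. We split the perturbation into independent pieces of decreasing strength, and follow the resolvent towards the real axis as they are added. This is a discrete form of the method of characteristics \cite{SW}. Section 2 collects the tools, which are Gaussian concentration and integration by parts, used as in \cite{HT,BBH}.

The field $u$ has fewer parameters than a symmetric matrix on the energy shell, so it contains no GOE component. The key step, in Section 3, is that the difference between its covariance tensor and that of the GOE contracts when the spectral window shrinks. In Section 4 we can therefore replace the last piece by a GOE matrix. We then show that blocks of consecutive eigenvectors are almost invariant under rotations. A short monotonicity argument does this, in place of the eigenvector moment flow of \cite{BY}.

Section 5 treats the first and strongest piece. There a linear Boltzmann operator appears, as in \cite{Sp,EY}, and it produces $V$. In Section 6 we remove a frequency cutoff and deduce the theorems. The kernel estimates are in Appendix A. One of them is a form of Zygmund's $L^4$ inequality \cite{Zy}; see \cite{SSW} for related uses of planar Fourier analysis at weak disorder.

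\section{Gaussian Perturbations}

Sections 2--4 concern matrices only. Here $N$ is a large parameter. Dimensions, norms and reciprocals of imaginary parts are at most $N^{O(1)}$. An event is \emph{overwhelming} if it has probability $1-O(N^{-B})$ for all $B$. We write $a\prec b$ if, for each $\epsilon>0$, the event $|a|\le N^\epsilon b$ is overwhelming. For positive matrices this refers to quadratic forms. A random $o(1)$ is overwhelmingly bounded by a deterministic one. By a net argument, such bounds hold simultaneously for all spectral parameters. The letter $C$ denotes absolute constants.

Let $H$ be real symmetric, with resolvent $G(z)=(H-z)^{-1}$. Let $Y$ be an independent centered Gaussian real symmetric matrix, and put $S[Z]=\E\,YZY$. If $H$ is random we condition on it. Given $\eta>0$, put
\[
K=|H-i\eta|^{-1}.
\]
The operator norm is $\|\cdot\|$ and the Hilbert--Schmidt norm is $\|\cdot\|_2$. For a tensor $Z$ with $k$ legs put
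\[
Z^\sharp=(K^{1/2})^{\otimes k}Z,\qquad \|Z\|_K=\|Z^\sharp\|_2 .
\]
For a matrix this means $Z^\sharp=K^{1/2}ZK^{1/2}$, and we also put $Z^\flat=K^{-1/2}ZK^{-1/2}$. For a linear map $L$ on matrices put $L^\sharp[Z]=L[Z^\sharp]^\sharp$.

\begin{lemma}\label{L1}
Suppose that for some $c>0$, and all matrices $Z$,
\[
S[K]\prec1+N^{-c}(\eta K)^{-1},\qquad \eta\,\E|\tr Y^\sharp Z|^2\le v^2\|Z\|_2^2 .
\]
Let $0\le t\le2\eta$, let $m\prec1$ be real, and let $G'$ be the resolvent of $H'=H+\sqrt t\,Y+tm$. Let $R\ge1$. The following hold for spectral parameters with $|z|\ll\eta$ and $|\im z|\gg\eta/R$.

(a) $\|G'(z)^\flat\|\prec R$.

(b) For real $|x|\le\eta$,
\[
|H'-x-i\eta/R|^{-1}\prec K+\int_{\eta/R}^\eta\im G'(x+iy)\frac{dy}y\prec RK .
\]

(c) Let $\ell$ be a linear map from matrices to a Euclidean space, and put $\mathbf G=G'(z_1)^\flat\otimes\dots\otimes G'(z_k)^\flat$. Then
\begin{gather*}
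\|\ell(G'(z)^\flat-\E G'(z)^\flat)\|_2\prec R^2v\|\ell\|_2,\\
\langle Z',(\mathbf G-\E\mathbf G)Z\rangle\prec R^{k+1}v\|Z\|_2\|Z'\|_2 .
\end{gather*}
\end{lemma}

\begin{proof}
Put $K_y=|H-iy|^{-1}$ and $y_0=N^\epsilon\eta$. A centered Gaussian symmetric matrix $Z$ satisfies $\|Z\|\prec\|\E Z^2\|^{1/2}$ \cite{Tr}. For $Z=\sqrt t\,K_{y_0}^{1/2}YK_{y_0}^{1/2}$ we have $\|\E Z^2\|\prec N^{-\epsilon}+N^{-c}$, since $K_{y_0}\le K$. So $\|Z\|\le1/4$ overwhelmingly. On this event the Neumann series gives
\begin{equation}\label{neumann}
\|K_y^{-1/2}G'(iy)K_y^{-1/2}\|\le2\qquad(y\ge y_0).
\end{equation}
As $G'G'^*=\im G'/y_0$ at $iy_0$, we get $\|K^{-1/2}G'(iy_0)\|^2\le2/y_0$. Now (a) follows from
\[
G'(z)=G'(iy_0)+(z-iy_0)\,G'(iy_0)\,\frac{H'-iy_0}{H'-z}\,G'(iy_0).
\]

For (b) use $|\lambda-iy|^{-1}\asymp\int_y^\infty\im(\lambda-iy')^{-1}dy'/y'$. By \eqref{neumann} and $K_y\le\min(K,1/y)$, it gives $|H'-iy_0|^{-1}\ll K\log N$. Hence $|H'-x-i\eta|^{-1}\prec K$, and (b) follows from the same formula and (a).

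On the same event, the resolvent identity shows that $G'(z)^\flat$ is a Lipschitz function of $\sqrt t\,Y^\sharp$ for the norms $\|\cdot\|_2$, with constant $N^{O(\epsilon)}R^2$. Extend each scalar quantity in (c) to a Lipschitz function on the whole space, and apply Gaussian concentration.
\end{proof}

In the next lemma a subscript in parentheses names the legs on which an operator acts.

\begin{lemma}\label{L2}
Let $\Sigma$ be a deterministic matrix for which $M=(H+tm-z_1-t\Sigma)^{-1}$ exists, and put $F=t(S[G'(z_1)]-\Sigma)^\sharp$. Then
\[
\E\mathbf G=M^\flat\otimes\E\bigotimes_{j\ge2}G'(z_j)^\flat
+M^\flat_{(1)}\,\E\Big[\Big(F_{(1)}+t\sum_{j\ge2}G'(z_j)^\flat_{(j)}S^\sharp_{(1j)}\Big)\mathbf G\Big].
\]
\end{lemma}

\begin{proof}
Insert $G'(z_1)=M-M(\sqrt t\,Y+t\Sigma)G'(z_1)$ and integrate by parts in $Y$. The derivative of the first resolvent gives $S[G'(z_1)]$. That of the $j$-th gives $\E\,Y_{(1)}Y_{(j)}=S_{(1j)}$.
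\end{proof}

Both lemmas remain true if the tensors have further legs on which nothing acts.

\section{Descent to the Level Spacing}

Let $W$ be a GOE matrix with $\E W_{ab}W_{cd}=(\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc})/N$. Note that $N$ is not the dimension; $N/\pi$ will be the density of eigenvalues. Consider the tensor $D=\E\,Y\otimes Y-\E\,W\otimes W$. Contracting two of its four legs against a symmetric matrix gives one of the two maps
\[
D_1[Z]=S[Z]-\frac{\tr Z+Z^t}N,\qquad D_2[Z]=\E(Y\tr YZ)-\frac{Z+Z^t}N .
\]

Fix a real symmetric matrix $A$, real numbers $b,m\prec1$, and a constant $q\ge0$. Scales $\eta$ are fixed powers of $N$. We put
\[
n=N\eta,\qquad \mathcal D=\{w:\ |\re w|\le2\eta,\ \eta/2\le\im w\le5\eta\}.
\]
We call $H$ \emph{regular at scale $\eta$} if, for some $c>0$ and all $w,w_j\in\mathcal D$,
\begin{gather}
\tr K\prec N,\qquad S[K]\prec1+N^{-c}(\eta K)^{-1},\qquad\|A\|_K\prec1,\label{R1}\\
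N^{-1}\tr G(w)+b=m+i+o(1),\qquad \tr AG(w)\prec N^{-c},\label{R2}\\
\tr\prod_{j=1}^2\big(A\im G(w_j)\big)=q+o(1),\qquad
\tr\prod_{j=1}^4\big(A\im G(w_j)\big)\prec N^{-c}.\label{R3}
\end{gather}
In that case $\eta\|K\|_2\prec\sqrt n$. The distance from $Y$ to the GOE at this scale is measured by
\begin{gather*}
\theta=\eta\|D\|_K,\qquad\gamma=\eta\max_i\|D_i^\sharp\|\le\theta,\\
\beta=\eta\sup_{w\in\mathcal D}\big(\|D_1[G(w)]-b\|_K+\|D_2[G(w)]\|_K\big).
\end{gather*}
Lemma \ref{L1} applies with $v=(\gamma+2/n)^{1/2}$. Put
\[
\rho=\beta+(1+\theta)v .
\]

\begin{proposition}\label{P1}
There is an absolute $C_0$ with the following property. Let $R=N^\epsilon$, and let $H$ be regular at scale $\eta$ with $\rho\prec R^{-C_0}$. Let $\eta\le t\le2\eta$, $|x|\le\eta/2$ and $H'=H+\sqrt t\,Y+tm$. Then $H'-x$ is regular at scale $\eta/R$, and its parameters satisfy
\begin{equation}\label{rec}
\gamma'\prec R\gamma,\qquad\beta'\prec\beta+R^3\theta v,\qquad\theta'\prec(\theta+\beta)/R .
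\end{equation}
Moreover \eqref{R2}, \eqref{R3} and the bound $\tr(KA\im G'(z)A)\prec1$ hold for $G'$ throughout the rectangle $|\re z|\le\eta$, $\eta/2R\le\im z\le\eta$.
\end{proposition}

\begin{proof}
\emph{One resolvent.} Let $z$ lie in the larger rectangle $|\re z|\le3\eta/2$, $\eta/4R\le\im z\le2\eta$. In Lemma \ref{L2} take the scalar $\Sigma=N^{-1}\E\tr G'(z)+b$. Then $M=G(w)$ with $w=z+t(\Sigma-m)$. Suppose for the moment that $w\in\mathcal D$, so that $\|M^\flat\|\ll1$. Put $d=\|\E G'^\flat-M^\flat\|_2$. By Lemma \ref{L1}(c),
\begin{equation}\label{betaz}
\beta(z):=\eta\big(\|D_1[G']-b\|_K+\|D_2[G']\|_K\big)\prec\beta+\gamma d+R^2\theta v .
\end{equation}
We have
\[
F=t(D_1[G']-b)^\sharp+\frac tN(\tr G'-\E\tr G')K+\frac tNKG'^\flat K .
\]
The last two terms have Hilbert--Schmidt norms $\prec R^2v$ and $\prec R/\sqrt n$. So $\|F\|_2\prec R^2\rho+\gamma d$, and Lemma \ref{L2} with $k=1$ gives $d\prec R^3\rho+R\gamma d$. Since $\gamma\le\rho^2$, we find
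\begin{equation}\label{one}
d\prec R^3\rho,\qquad\|F\|_2\prec R^2\rho,\qquad\beta(z)\prec\beta+R^3\theta v .
\end{equation}
With Lemma \ref{L1}(c) this gives, for any deterministic $B$,
\begin{equation}\label{oneB}
\tr B(G'(z)-G(w))\prec R^3\rho\|B\|_K .
\end{equation}
Taking $B=1$ shows that $\Sigma=m+i+o(1)$, so $w=z+it+o(\eta)$.

This argument is valid for all $0\le t\le2\eta$. Start at $t=0$ and $z=w=i\eta$, increase $t$ to its given value, and then move $z$. The point $z+it$ stays at distance $\gg\eta$ from the boundary of $\mathcal D$. By continuity $w\in\mathcal D$ throughout. In the lower half plane put $w(\bar z)=\overline{w(z)}$.

\emph{Several resolvents.} Let $Z,Z'$ be deterministic tensors with $k\le4$ legs, and let the $z_j$ lie in the smaller rectangle or its conjugate. Suppose that contracting any two legs of $Z$ against $\eta G'(z_i)G'(z_j)$ gives a tensor with $\|\cdot\|_K\prec\tau$. We claim that
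\begin{equation}\label{tensor}
\Big\langle Z',\Big(\bigotimes_jG'(z_j)-\bigotimes_jG(w(z_j))\Big)Z\Big\rangle\prec R^C\rho\,\|Z'\|_K(\|Z\|_K+\tau).
\end{equation}
Any of the legs may carry $K$ in both products instead of a resolvent.

By Lemma \ref{L1}(c) we may pass to the expectation. We then use Lemma \ref{L2} to replace the resolvents one at a time. The term with $F$ is bounded by \eqref{one}. The map $tS^\sharp$ is the sum of three parts. The first is $tD_1^\sharp$, of norm at most $2\gamma$. The second comes from the transpose and has norm at most $2/n$. The third is $B\mapsto tN^{-1}K\tr KB$. Applied to legs $i,j$ of $\mathbf GZ^\sharp$, it contracts $Z$ against $G'(z_i)G'(z_j)$. It therefore contributes $\prec R^C\tau\|K\|_2/N\prec R^C\tau/\sqrt n$. This proves \eqref{tensor}.

For $Z=\eta D$ we may take $\tau=R(\beta+R^3\theta v)$. Indeed $G'(z_i)G'(z_j)$ is a divided difference of $G'$, in which the real constant $b$ cancels. If $z_i,z_j$ lie in opposite half planes, use \eqref{one} and $|z_i-z_j|\ge\eta/R$. Otherwise use \eqref{one} and Cauchy's estimate in the larger rectangle. In the same way \eqref{oneB} allows $\tau=R$ for $Z=A$. For $Z=A\otimes A$ we may take $\tau=R^2$, because $\eta\|AG'G'A\|_K\prec R^2\|A\|_K^2$.

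\emph{Conclusion.} For $C_0$ large, \eqref{oneB} and \eqref{tensor} give the last assertion of the proposition. For the quartic trace take $Z=A\otimes A$ and let $Z'$ be the same tensor with its legs permuted.

Let $K'=|H'-x-i\eta/R|^{-1}$. Bound each factor of $K'^{\otimes k}$ by the first inequality of Lemma \ref{L1}(b), and apply \eqref{tensor} to each resulting term. Since $\im G(w)\ll K$ on $\mathcal D$, we obtain $\|A\|_{K'}\prec1$ and
\[
(R\theta')^2=\eta^2\langle D,K'^{\otimes4}D\rangle\prec\theta^2+R^C\rho\,\theta(\theta+\beta).
\]
This is the third bound in \eqref{rec}. The other two follow from $K'\prec RK$ and \eqref{one}.

Finally $S[G']=\Sigma+F^\flat/t$, so $S[\im G']\prec1+R^{-1}(\eta K)^{-1}$. Also $(\eta K)^{-1}\prec(\eta K'/R)^{-1}$. Lemma \ref{L1}(b) now gives the bounds for $\tr K'$ and $S[K']$ in \eqref{R1}.
\end{proof}

We now iterate. Put
\[
H_*=H+\sqrt{2\eta}\,Y+2\eta m .
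\]
Let $\lambda_j,\mathbf e_j$ be its eigenvalues and real unit eigenvectors, let $P_I$ be its spectral projections, and put $a_j=\langle A\mathbf e_j,\mathbf e_j\rangle$. If $H$ is regular at scale $\eta$, then $|H_*-i\eta|^{-1}\prec K$ by Lemma \ref{L1}(b). Hence, by Cauchy--Schwarz,
\begin{equation}\label{tails}
\sum_j\frac1{|\lambda_j-i\eta|}\prec N,\qquad\sum_j\frac{|a_j|}{|\lambda_j-i\eta|^2}\prec\frac{\sqrt n}\eta .
\end{equation}

\begin{proposition}\label{P2}
Let $H$ be regular at scale $\eta$ with $\rho\prec N^{-c}$, and let $0<\epsilon<c/2$.

(i) Let $|x|\le\eta/2$ and $\eta'=N^{\epsilon-1}$. Then $H_*-x$ has the law of $H'+\sqrt{2\eta'}\,Y+2\eta'm$, where $H'$ is independent of $Y$ and regular at scale $\eta'$, and
\[
\rho'\prec N^{-\epsilon/2},\qquad\beta'+\gamma'+\theta'v'\prec N^{-c/2}.
\]

(ii) If $I\subset[-\eta/2,\eta/2]$ has length $1/N$, then $\tr P_I\prec1$ and $\|P_IAP_I\|_2\prec1/N$.

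(iii) There is $\ell=N^{\epsilon'-1}$, with $0<\epsilon'<\epsilon$, such that the following holds. If $I\subset[-\eta/4,\eta/4]$ has length $\ell$, $k=\tr P_I$ and $B=NP_IAP_I$, then
\[
k\sim N\ell/\pi,\qquad\tr B=o(k),\qquad\tr B^2=(q+o(1))k^2,\qquad\|B\|=o(k).
\]
\end{proposition}

\begin{proof}
(i) Choose a small power $R$ of $N$ such that $R^{C_0}\le N^{\epsilon/4}$ and $\eta/\eta'$ is an integer power of $R$. Put $\eta_i=\eta R^{-i}$. Split the Gaussian perturbation into independent pieces, and apply Proposition \ref{P1} with $t=2(\eta_i-\eta_{i+1})$, recentering at $x$ in the first step. The number of steps is bounded. Induction on \eqref{rec} gives
\[
v_i\prec R^{i/2}v,\qquad\theta_i\prec\theta R^{-i}+R^3\rho,\qquad\theta_iv_i\prec\rho,\qquad\beta_i\prec R^3\rho,
\]
and
\[
\gamma_i\prec\min(R^i\gamma,\theta_i)\prec(\gamma\theta)^{1/2}+R^3\rho\prec R^3\rho .
\]
So $\rho_i\prec R^3\rho^{1/2}+(N\eta_i)^{-1/2}\prec N^{-\epsilon/2}$, which permits the next step.

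(ii) Apply (i) at the center of $I$, and let $K'=|H'-i\eta'|^{-1}$. Lemma \ref{L1}(b) gives $P_I\prec\eta'K'$. Hence $\tr P_I\prec N^\epsilon$ and $\|P_IAP_I\|_2\prec\eta'$, and $\epsilon$ is arbitrary.

(iii) Apply (i) at the center $x$ of $I$. Then apply Proposition \ref{P1} once more, with $t=2\eta'$, to reach the resolvent $G_*$ of $H_*$. Put
\[
\zeta=\eta'/R,\qquad\ell=\eta'/\sqrt R,\qquad P=\frac1\pi\int_I\im G_*(y+i\zeta)\,dy .
\]
Then $\tr P\sim N\ell/\pi$, $\tr PA=o(\ell)$, $\tr(PA)^2=(q+o(1))(\ell/\pi)^2$ and $\tr(PA)^4=o(\ell^4)$. Since $P_I\le3P$, the last estimate gives $\|B\|=o(N\ell)$. Next,
\[
|P-P_I|\ll\int_{|y-x|\le\eta'}\frac{\zeta\,\im G_*(y+i\zeta)}{\zeta+\operatorname{dist}(y,\partial I)}\,dy+\frac{\ell\zeta}{|H_*-x-i\eta'|^2},
\]
and the last term is $\prec\zeta K'$. Hence $\tr|P-P_I|\prec N\zeta$ and $\tr(|P-P_I|APA)\prec\zeta\ell$. These give the claims for $k$ and $\tr B^2$.

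In $\tr(P-P_I)A$, the eigenvalues with $|\lambda_j|\le\eta/2$ contribute $\prec\zeta$, by (ii). The others contribute $\prec\ell N\zeta/\sqrt n$, by \eqref{tails}. Both are $o(\ell)$, since $n^{-1/2}\le\rho$.
\end{proof}

\section{Distribution of the Matrix Elements}

Let $\mu_p$ be the $p$-th moment of the centered Gaussian of variance $2q$.

\begin{proposition}\label{P3}
Let $H$ be as in Proposition \ref{P2}, let $p\ge0$ and let $\epsilon_0>0$. There is $0<\epsilon<\epsilon_0$ such that, for $J=[-\frac14N^{\epsilon-1},\frac14N^{\epsilon-1}]$,
\begin{equation}\label{mom}
\frac\pi{N|J|}\sum_{\lambda_j\in J}(Na_j)^p\longrightarrow\mu_p\qquad\text{in }L^2 .
\end{equation}
With probability $1-O(N^{-\epsilon})$, the eigenvalues in $2J$ are $N^{-1-\epsilon_0}$-separated.
\end{proposition}

By Proposition \ref{P2}(i) we may assume from now on that
\begin{equation}\label{last}
n=N^\epsilon,\quad J=[-\eta/4,\eta/4],\quad\rho\prec n^{-1/2},\quad\beta+\gamma+\theta v\prec N^{-c/2},
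\end{equation}
where $\epsilon$ is as small as we wish and $c$ does not depend on $\epsilon$. The case $p=0$ of \eqref{mom} follows from Proposition \ref{P2}(iii).

We first treat
\[
H_W=\bar H+\sqrt{2\eta}\,W,\qquad\bar H=H+2\eta(m-b).
\]
Section 3 applies to it, with $D=0$ and with $(b,m)$ replaced by $(0,m-b)$. In the next two lemmas $\lambda_j,\mathbf e_j$ refer to $H_W$. Put $s^2=2\eta/N$ and $h_{jl}=\langle\bar H\mathbf e_j,\mathbf e_l\rangle$. With respect to Lebesgue and Haar measure, the eigenvalues and eigenvectors have density proportional to
\begin{equation}\label{dens}
\prod_{j<l}|\lambda_j-\lambda_l|\ \exp\Big(\sum_j\frac{2\lambda_jh_{jj}-\lambda_j^2}{4s^2}\Big).
\end{equation}
If $|\lambda_j|\le\eta$, then $\mathbf e_j\mathbf e_j^t\prec\eta K$ by Lemma \ref{L1}(b). So $\langle K^{-1}\mathbf e_j,\mathbf e_j\rangle\prec\eta$, and therefore
\begin{equation}\label{hjj}
h_{jj}\prec\eta .
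\end{equation}

\begin{lemma}\label{L3}
The limit \eqref{mom} holds for $H_W$.
\end{lemma}

\begin{proof}
Condition on the eigenvalues, listed in increasing order. Let $\varrho$ be the conditional density of the eigenvectors, and let $\bar h_j$ be the conditional mean of $h_{jj}$. Let $L_{jl}$ generate the rotation of $\mathbf e_j$ towards $\mathbf e_l$. Then
\[
L_{jl}\log\varrho=(\lambda_j-\lambda_l)h_{jl}/s^2,\qquad L_{jl}h_{jl}=h_{ll}-h_{jj}.
\]
From $\int L_{jl}(h_{jl}\varrho)=0$ we get
\begin{equation}\label{fisher}
\int(L_{jl}\log\varrho)^2\varrho=\frac{(\lambda_l-\lambda_j)(\bar h_l-\bar h_j)}{s^2}.
\end{equation}
In particular $\bar h_j$ increases with $j$.

Cut $J$ into intervals $I$ of length $\ell$ as in Proposition \ref{P2}(iii), with $N\ell\le n^{1/10}$. The remainder is negligible by Proposition \ref{P2}(ii). Let $\mathcal I_I$ be the sum of \eqref{fisher} over the pairs with $\lambda_j,\lambda_l\in I$. By monotonicity and \eqref{hjj}, the oscillations of $\bar h_j$ on the intervals $I$ have sum $\prec\eta$. So the average of $\mathcal I_I$ over $I$ is
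\[
\prec(N\ell)^2\ell^2/s^2\ll n^{-1/2}.
\]

Let $SO(k)$ act on the $k$ eigenvectors belonging to $I$. The operator $-\sum_{j<l}L_{jl}^2$ on $SO(k)$ has spectral gap $k-1$. Apply the Poincar\'e inequality to $\sqrt\varrho$ on each orbit. It shows that an independent Haar rotation changes the law of the eigenvectors by $O(\mathcal I_I^{1/2})$ in total variation. On average this saves a power of $N$. Since $Na_j\prec1$, it is enough to prove that
\[
m_p=\frac1k\sum_{j\le k}B_{jj}^p\longrightarrow\mu_p\quad\text{in }L^2,
\]
where $B$ is as in Proposition \ref{P2}(iii) and its entries are taken in a Haar random basis.

The entry $B_{11}$ has the law of $\langle B\mathbf x,\mathbf x\rangle/|\mathbf x|^2$ for a standard Gaussian vector $\mathbf x$, and this ratio is independent of $|\mathbf x|$. The $r$-th cumulant of $\langle B\mathbf x,\mathbf x\rangle/k$ is $2^{r-1}(r-1)!\,k^{-r}\tr B^r$. It tends to $2q$ for $r=2$ and to $0$ otherwise. Hence $\E B_{11}^r\to\mu_r$ for all $r$. Finally $L_{jl}m_p=2pk^{-1}(B_{jj}^{p-1}-B_{ll}^{p-1})B_{jl}$, so the Poincar\'e inequality gives
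\[
\operatorname{Var}m_p\ll k^{-2}\|B\|^2\,\E B_{11}^{2p-2}=o(1).\qedhere
\]
\end{proof}

\begin{lemma}\label{L4}
Let $N^{-1}\le\xi\le1$. The probability that $H_W$ has two eigenvalues in $[-\eta,\eta]$ within $\xi/N$ of each other is $O(n^9\xi)$.
\end{lemma}

\begin{proof}
Label the eigenvalues at random, and condition on everything in \eqref{dens} except $\lambda_1$. By \eqref{tails} and \eqref{hjj} we may restrict to the case $|h_{11}|\le n\eta$ and $\sum_{l\ne1}|\lambda_l-i\eta|^{-1}\le nN$. Then $O(n^2)$ of the $\lambda_l$ lie in $[-4\eta,4\eta]$. On $[-2\eta,2\eta]$ the density of $\lambda_1$ is the modulus of a polynomial of degree $O(n^2)$, times a factor with logarithmic derivative $O(nN)$.

Nikolskii's inequality \cite[Ch.~4]{DL} says that $\sup_I|P|\ll(1+\deg P)^2|I|^{-1}\int_I|P|$. Apply it on intervals of length $1/(nN)$. It bounds the density on $[-\eta,\eta]$ by $O(n^5N)$ times the conditional probability that $|\lambda_1|\le2\eta$. The set of bad values of $\lambda_1$ has measure $O(n^2\xi/N)$. Now sum over the labels. The expected number of eigenvalues in $[-2\eta,2\eta]$ is $O(n^2)$, by \eqref{tails}.
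\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
\emph{Comparison.} For $0\le r\le1$ let $G_r$ be the resolvent of
\[
H_r=\bar H+\sqrt{2\eta}\,\big(\sqrt r\,Y+\sqrt{1-r}\,W\big)+2\eta rb .
\]
This joins $H_W$ to $H_*$, and Lemma \ref{L1} and \eqref{tails} hold for every $r$. Let $\zeta\le1/N$, and suppose that $R=\eta/\zeta$ is a fixed power of $n$. We choose $\epsilon$ small in terms of that power. Let $z=y+i\zeta$ with $|y|\le\eta$.

Apply Lemma \ref{L2} to $G_r(z)$, with the scalar $\Sigma\prec1$ for which $M=G(i\eta)$. Define $d$ and $\beta(z)$ as in \eqref{betaz}, which remains valid. Now $\|F\|_2\prec\beta(z)+R\sqrt n$ and $d\prec R\,\E\|F\|_2$. By \eqref{last} it follows that $\beta(z)\prec R^3N^{-c/2}$. Put
\[
x(y)=N\zeta\im\tr AG_r(y+i\zeta),\qquad x_0(y)=\zeta\im\tr G_r(y+i\zeta).
\]
By \eqref{tails} both are $\prec n^{3/2}$, and
\begin{equation}\label{xint}
\frac1\zeta\int_{-\eta}^\eta x_0(y)\,dy\prec n,\qquad\frac1\zeta\int_{-\eta}^\eta|x(y)|\,dy\prec n^{3/2}.
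\end{equation}
Each has the form $\im\tr BG_r$ with $\|B\|_K\prec\sqrt n$.

Let $\varphi$ be a fixed smooth function of two such quantities, whose derivatives grow at most polynomially. Gaussian integration by parts writes $\frac d{dr}\E\varphi$ as the expectation of derivatives of $\varphi$ times terms
\[
\eta\tr\big(G_rBG_r(D_1[G_r]-b)\big),\qquad\eta\tr\big(G_rBG_r\,D_2[G_rB'G_r]\big),
\]
taken at the given spectral parameters or their conjugates. As $\|(G_rBG_r)^\flat\|_2\prec R^2\|B\|_K$, these are $\prec R^C(\beta(z)+\gamma)$. Hence
\begin{equation}\label{comp}
\E\varphi(H_*)-\E\varphi(H_W)\prec R^{O(1)}N^{-c/2}.
\end{equation}

\emph{Gaps.} Let $\xi=n^{-L}$, with $L$ large in terms of $p$, and take $\zeta=\xi/N$. Let $0\le\varphi\le1$ vanish on $(-\infty,1.1]$ and equal $1$ on $[1.2,\infty)$. Put
\[
\mathcal N=\frac1\zeta\int_{|y|\le3\eta/4}\varphi(x_0(y))\,dy .
\]
By \eqref{xint}, $\mathcal N\prec n$. By \eqref{tails}, $\mathcal N=0$ if the eigenvalues in $[-\eta,\eta]$ are $\sqrt\xi/N$-separated. If two eigenvalues in $2J$ are within $\zeta$, then $x_0\ge32/25$ within $\zeta/4$ of their midpoint, so $\mathcal N\ge1/2$. By Lemma \ref{L4} and \eqref{comp}, the eigenvalues of $H_*$ in $2J$ are $\xi/N$-separated outside an event of probability $\prec n^{10}\sqrt\xi$. For $L\epsilon<\epsilon_0$ this proves the second assertion.

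\emph{Moments.} Now let $p\ge1$ and $\zeta=\xi^3/N$. Put $c_p=\int_{\mathbb R}(1+y^2)^{-p}dy$ and
\[
\mathcal S=\frac\pi{N|J|}\cdot\frac1{c_p\zeta}\int_Jx(y)^p\,dy .
\]
By \eqref{xint}, $\mathcal S\prec n^{3p/2}$. Suppose that the eigenvalues in $2J$ are $\xi/N$-separated. In
\[
x(y)=\sum_j\frac{Na_j\,\zeta^2}{(\lambda_j-y)^2+\zeta^2}
\]
the terms other than the one nearest to $y$ then contribute $\prec\xi^4n^{3/2}$, by \eqref{tails}. Also $Na_j\prec1$ for $\lambda_j\in2J$. So $\mathcal S$ differs from the left side of \eqref{mom} by $\prec n^{-1}+\xi n^{3p/2+1}$, where the first term accounts for the ends of $J$.

For large $L$ the difference therefore tends to $0$ in $L^2$, for both $H_*$ and $H_W$. By Lemma \ref{L3}, $\E(\mathcal S-\mu_p)^2\to0$ for $H_W$. By \eqref{comp} the same is true for $H_*$.
\end{proof}

\section{The Classical Variance}

We return to the surface. Fix $T_0\in[T,2T]$; all estimates are uniform in $T_0$. Put $s=(\Delta-\frac14)^{1/2}$. Take $\chi\in C_c^\infty((\frac14,4))$ with values in $[0,1]$ and equal to $1$ on $[\frac12,3]$, and write $\chi$ also for the operator $\chi(s/T)$. We work on the real span $\mathcal H$ of the eigenfunctions with $T/4\le s\le4T$. Put
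\begin{gather*}
N=\tfrac12|X|T_0,\qquad H_0=\frac{s^2-T_0^2}{2T_0},\qquad Y=-\nu^{-1/2}\chi u\chi,\\
\nu=\frac{T_0}{4\pi Q^2}\int_0^{2\pi}f\Big(\frac{2T_0\sin(\vartheta/2)}Q\Big)^2d\vartheta\asymp\frac1Q,\qquad
\kappa=\nu\Big(\frac{\frac14+T_0^2}{2T_0T^\alpha}\Big)^2 .
\end{gather*}
Let $\Lambda=T^\delta$. By \eqref{range}, both $\kappa$ and $\Lambda^2/\kappa$ grow like positive powers of $T$. We write $a\lesssim b$, or $a=O^*(b)$, for $a\prec\Lambda^Cb$. Put
\[
M_w=(H_0-w)^{-1},\qquad K_0=|H_0-i\kappa|^{-1}.
\]
From now on $\sharp$ and $\flat$ refer to $K_0$.

Let $r_0=\Lambda/Q$. For an operator $Z$ on $\mathcal H$, let $JZ$ be the kernel of $\chi Z\chi$ near the diagonal:
\[
JZ(x,\p)=(\chi Z\chi)(x,\exp_x\p),\qquad\p\in T_xX,\ |\p|\le r_0 .
\]
We view it in $L^2(dx\,d\p)$, and we put $J^\sharp Z=JZ^\sharp$. Define a map to $L^2(SX,dx\,de)$ by
\[
\cF F(x,e)=\Big(\frac{T_0}{2\pi}\Big)^{1/2}\int_{|\p|\le r_0}F(x,\p)\exp(-iT_0\langle\p,e\rangle)\,d\p .
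\]
Let $\cX$ be the geodesic vector field. Let $\mathcal P$ be convolution on the fibres of $SX$ with the probability density proportional to $f(T_0|e-e'|/Q)^2$. The following is proved in Appendix A.

\begin{lemma}\label{L5}
There are real $b,m\prec1$ and a function $\Sigma(s)$ such that the following hold for $w,w'$ with imaginary part at least $\kappa/2$ and modulus at most $\kappa\Lambda$. Errors are in operator norm.

(a) $\tr K_0\prec N$, $(\chi K_0\chi)(x,x)\prec T$, $S[K_0]\prec1$, and $\E|\tr Y^\sharp Z|^2\lesssim\|Z\|_2^2/T$.

(b) $S[M_w]=\Sigma+O^*(1/T)$ and $\Sigma(s)-m-i\lesssim(1+|s-T_0|)/T$. Also $N^{-1}\tr M_w+b=m+i+O^*(1/T)$, and $\tr YM_w\prec T^{-B}$ for all $B$.

(c) $S=J^*\mathbf cJ+O(T^{-\infty})$, where $\mathbf c$ is multiplication by a function of size $\lesssim T$. Also $\|J^\sharp\|^2+\|\cF\|^2\lesssim1/T$ and $\cF\mathbf c\cF^*=2\mathcal P+O^*(1/T)$.

(d) $J(M_w\otimes M_{w'})J^*=O^*(T^{-3/2})$, and
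\[
J(M_w\otimes M_{\bar w'})J^*=\cF^*\big(-i(w-\bar w')-\cX\big)^{-1}\cF+O^*(T^{-3/2}).
\]
\end{lemma}

Let $\eta=N^{-\sigma}$, where $\sigma>0$ is a small absolute constant, and assume $\delta_0\le\sigma$. We write $\varepsilon$ for any quantity that is $\prec\eta^{-C}T^{-1/2}$. Only finitely many values of $C$ occur, and we fix $\sigma$ so that always $\varepsilon\prec T^{-1/3}$. Put $\kappa_0=\kappa-2\eta$ and
\[
\cR(y)=\big(y-\cX+2\kappa_0(1-\mathcal P)\big)^{-1}.
\]
This is the resolvent of the motion that follows geodesics and turns, at rate $2\kappa_0$, through a random angle distributed according to $\mathcal P$.

\begin{lemma}\label{L6}
Suppose that $\eta\ll|y|\ll\re y\ll1$, and let $\Pi$ be the projection onto the constants. Then $\cR(y)=\Pi/y+O^*(1)$. For an observable $\psi$ we have $\langle\cR(y)\psi,\psi\rangle\ll1$, and this tends to $\pi|X|V(\psi,\psi)$ if $y\to0$.
\end{lemma}

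\begin{proof}
For the first claim we use the hypocoercivity argument of \cite{DMS}. Let $F=\cR(y)h$, where $h$ has mean zero. Write $F=F_0+F_1$, where $F_0$ is the fibre average. The turning angles have a smooth density at the scale $1/\Lambda$, so $1-\mathcal P\gg\Lambda^{-2}$ on functions with fibre average zero. Pairing the equation with $F$ gives $\|F_1\|^2\lesssim\|h\|\|F\|$.

Now pair it with $F'=\cX\Delta^{-1}F_0$. This function has fibre average zero, and $\|F'\|+\|\cX F'\|\ll\|F_0\|$. The fibre average of $\cX F'$ is $-F_0/2$. We get $\|F_0\|\lesssim\|h\|+\|F_1\|$. Hence $\|F\|\lesssim\|h\|$.

The motion is right multiplication by a random element $\mathbf g_t\in PSL(2,\mathbb R)$, and
\[
\langle\cR(y)\psi,\psi\rangle=\int_0^\infty e^{-yt}\,\E\langle\psi(\cdot\,\mathbf g_t),\psi\rangle\,dt .
\]
The spectral gap of $X$ gives $\langle\psi(\cdot\,\mathbf g),\psi\rangle\ll\|\mathbf g\|^{-c}$ for some $c>0$ \cite{Ra}. The turns are symmetric and of size $O(1/\Lambda)$, and their variance per unit time is $O(\kappa/\Lambda^2)$. By Bernstein's inequality the following event is overwhelming: on every unit time interval in $[0,T]$, the accumulated angle stays $o(1)$.

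On this event each unit increment of $\mathbf g_t$ is $\operatorname{diag}(e^{1/2},e^{-1/2})+o(1)$. Such matrices preserve and expand a fixed cone, so $\|\mathbf g_t\|\gg e^{t/4}$ for $t\le T$. For fixed $t$, $\mathbf g_t$ tends to the geodesic flow. The complementary event and the range $t>T$ are negligible. Dominated convergence finishes the proof, since $dx\,de$ has mass $2\pi|X|$ and the correlation function is even in $t$.
\end{proof}

Now let $\psi=\psi^\sym$. For $|\p|\le r_0$ put
\[
F_\psi(x,\p)=\frac1{(2\pi)^2}\int_{T_xX}\exp(i\langle\p,\xi\rangle)\,\psi(x,\xi/|\xi|)\,\chi(|\xi|/T)\,d\xi .
\]
This is real and even in $\p$, and $J^*F_\psi$ is a semiclassical quantization of $\psi$ at frequencies near $T_0$. Let $A$ be the symmetric part of $N^{-1/2}J^*F_\psi$. Then $\|A\|\ll N^{-1/2}$. Transposition changes $F_\psi$ pointwise by $O(r_0T^2)$. Hence
\begin{equation}\label{A}
\begin{gathered}
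A=N^{-1/2}J^*F_A,\qquad\|F_A\|\lesssim T,\qquad\|F_A-F_\psi\|\lesssim1,\\
\cF F_\psi=(T_0/2\pi)^{1/2}\psi+O(T^{-\infty}).
\end{gathered}
\end{equation}

\begin{proposition}\label{P4}
The matrix $H=H_0+\sqrt{\kappa_0}\,Y-2\eta m$ is regular at scale $\eta$, with $q=\frac12V(\psi,\psi)$ and $\rho\lesssim\sqrt\eta$.
\end{proposition}

\begin{proof}
In this proof $G$ is the resolvent of $H_0+\sqrt{\kappa_0}\,Y$, taken at $|z|\le\kappa$ and $|\im z|\ge\eta/2$. Put $x_0=2\eta m$ and $K=|H-i\eta|^{-1}$.

By Lemma \ref{L5}(a), Lemma \ref{L1} applies to $H_0$ at the scale $\kappa$, with $v\lesssim T^{-1/2}$. The map $S^\sharp$ has the same entries as the covariance operator of $Y^\sharp$. That operator is positive, with norm $\lesssim1/T$ and trace $\tr K_0S[K_0]\prec T$. Hence $\|S^\sharp\|_2\lesssim1$, and so $\|D_1^\sharp\|_2\lesssim1$.

\emph{One resolvent.} For $\im z>0$ put $w=z+\kappa_0(m+i)$ and $M=(H_0-z-\kappa_0\Sigma)^{-1}$. By Lemma \ref{L5}(b), $\|M^\flat-M_w^\flat\|\lesssim1/T$. Complete positivity gives $\|S[Z]\|\le\|Z^\flat\|\,\|S[K_0]\|$, so $S[M]=\Sigma+O^*(1/T)$.

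Let $Z=\E G^\flat-M^\flat$. In Lemma \ref{L2} we then have $F=\kappa_0S^\sharp[Z]+\varepsilon$ in Hilbert--Schmidt norm. It follows that
\[
\big\|\big(1-\kappa_0(M_w^\flat\otimes M_w^\flat)S^\sharp\big)Z\big\|_2\lesssim\varepsilon+\|Z\|_2^2 .
\]
Use the identity $(1-UU')^{-1}=1+U(1-U'U)^{-1}U'$ with $U'=J^\sharp$. By Lemma \ref{L5}(c),(d), we have $\|U'U\|\lesssim T^{-1/2}$, so the operator on the left has an inverse of norm $\lesssim1$. Thus $\|Z\|_2\lesssim\varepsilon+\|Z\|_2^2$.

At $z=i\kappa$ this holds with $\kappa_0$ replaced by any $t\in[0,\kappa_0]$, and $Z=0$ at $t=0$. By continuity, first in $t$ and then in $z$, we get $\|Z\|_2=\varepsilon$. With Lemma \ref{L1}(c),
\begin{equation}\label{law1}
\|\ell(G^\flat-M^\flat)\|_2\le\varepsilon\|\ell\|_2
\end{equation}
for every deterministic linear map $\ell$.

Taking for $\ell$ the maps that give $\tr G$ and $\tr AG$ proves \eqref{R2}. Here $\tr AM_w$ is negligible, because the kernel of $\chi^2M_w$ is radial and $\psi$ has mean zero. Taking for $\ell$ the evaluation of the kernel gives $J(G-M_w)=\varepsilon T$ pointwise. By Schur's test $S[G]=S[M_w]+\varepsilon$, and so $S[\im G]\prec1$. Lemma \ref{L1}(b) now gives
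\[
K\lesssim K_0/\eta,\qquad\tr K\prec N,\qquad S[K]\prec1 .
\]
The covariance operator of $\sqrt\eta\,K^{1/2}YK^{1/2}$ therefore has norm $\lesssim1/n$ and trace $\prec n$. The same is true for $W$. Hence $\theta\lesssim1$, and $D_2$ contributes $\lesssim1/n$ to $\gamma$.

Put $Z_0=\Sigma-m-i$. By \eqref{law1} and Lemma \ref{L5}(a),(b),
\begin{equation}\label{DG}
\|D_1[G]-b-Z_0\|_{K_0}+\|D_2[G]\|_{K_0}=\varepsilon,\qquad\|Z_0\|_{K_0}\lesssim1 .
\end{equation}
Moreover
\[
\eta^2\|Z_0\|_K^2\le\eta^2\,\|Z_0^*KZ_0\|\tr K\lesssim\eta N\|Z_0^2K_0\|\lesssim\eta .
\]
Thus $\beta\lesssim\sqrt\eta$.

\emph{Two resolvents.} Put $\cG=\E\,G(z_1)^\flat\otimes G(z_2)^\flat$ and $\cM=M_{w_1}^\flat\otimes M_{w_2}^\flat$, where $w_j=z_j+\kappa_0(m\pm i)$ according to the sign of $\im z_j$. Apply Lemma \ref{L2} with $k=2$, and pair with a unit tensor $Z'$. The factor $G(z_2)^\flat$ to the left of $S^\sharp$ can be replaced by $M_{w_2}^\flat$. Indeed \eqref{law1} applies to $\ell(Z)=S^\sharp[\bar Z'Z]$, and $\|\ell\|_2\lesssim1$. So in operator norm
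\[
\cG=\cM+\kappa_0\cM S^\sharp\cG+\varepsilon .
\]
Put $\cR=\cR(-i(z_1-z_2))$ if $\im z_1>0>\im z_2$, and $\cR=0$ if $z_1,z_2$ lie in the same half plane. Then $\|\cR\|\le1/\eta$. Solving the equation with Lemma \ref{L5}(c),(d) and the identity for $(1-UU')^{-1}$, we obtain
\begin{gather}
\cG=\cM+\kappa_0\cM J^{\sharp*}\mathbf c\,(1+\kappa_0\cF^*\cR\cF\mathbf c)\,J^\sharp\cM+\varepsilon,\label{law2}\\
J^\sharp\cG J^{\sharp*}=\cF^*\cR\cF+\varepsilon/T.\label{law3}
\end{gather}
By \eqref{law3}, \eqref{A} and Lemma \ref{L1}(c), for $z_1,z_2$ in the upper half plane,
\[
\tr\big(A\im G(z_1)\,A\im G(z_2)\big)=\frac{\re\langle\cR(-i(z_1-\bar z_2))\psi,\psi\rangle}{2\pi|X|}+\varepsilon .
\]
By Lemma \ref{L6} this is $\frac12V(\psi,\psi)+o(1)$ for $z_j\in x_0+\mathcal D$. It is $O(1)$ for $z_j=x_0+iy_j$ with $\eta\le y_j\le1$.

Now $K\asymp|H-i|^{-1}+\int_\eta^1\im G(x_0+iy)\,dy/y$. The terms of $\|A\|_K^2$ that involve $|H-i|^{-1}$ are $\ll\|A\|^2\tr K\prec1$. So $\|A\|_K\prec1$. The quartic trace in \eqref{R3} is then $\ll\eta^{-2}\|A\|^2\|A\|_K^2\prec1/(N\eta^2)$. This proves that $H$ is regular.

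\emph{The bound for $\gamma$.} We show that $\gamma\lesssim\eta$, which gives $\rho\lesssim\sqrt\eta$. Let $B=D_1^\sharp$, a real symmetric operator on matrices. The contribution of $D_1$ to $\gamma$ is at most
\[
\eta\,\big\||B|^{1/2}(K^\flat\otimes K^\flat)|B|^{1/2}\big\|,\qquad\text{and}\qquad K^\flat\lesssim1+\int_\eta^1\im G(x_0+iy)^\flat\frac{dy}y .
\]
So it suffices to show that
\[
|B|^{1/2}\big(G(z_1)^\flat\otimes G(z_2)^\flat\big)|B|^{1/2}=O^*(1)
\]
for $z_j=x_0\pm iy_j$ with $\eta\le y_j\le1$, and also when resolvents are replaced by $1$.

The eigenvalues of $|B|$ below $\eta^4$ contribute $O^*(1)$, by Lemma \ref{L1}(a). There are $\lesssim\eta^{-8}$ others. On their span we may replace the tensor product by its mean, by Lemma \ref{L1}(c) applied to each entry. By \eqref{law1} and \eqref{law2} the mean is $O^*(1)$, unless there are two resolvents in opposite half planes.

In that case put $y=y_1+y_2$. By \eqref{law2} and Lemma \ref{L6}, $\cG=U+O^*(1)$, where $U$ has rank one and norm $\lesssim1/y$. The resolvent identity gives
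\[
iy\,\cG[K_0]=Z_1,\qquad\text{where } Z_1=\E G(z_1)^\flat-\E G(z_2)^\flat .
\]
We have $\|BZ_1\|_2\lesssim1$ by \eqref{DG}. The range $|s-T_0|\le\kappa$ shows that $\|Z_1\|_2\ge\Lambda^{-C}\sqrt T$. Also $\|K_0\|_2\lesssim\sqrt T$. So the range of $U$ contains a vector $Z_1+O^*(y\sqrt T)$.

If $y$ is below a sufficiently large fixed power of $1/\Lambda$, it follows that $\|BU\|\lesssim y\|U\|\lesssim1$. For larger $y$ this bound is trivial. Hence $\|B\cG\|\lesssim1$, and $\|\cG B\|\lesssim1$ by transposition. The three lines theorem gives $\||B|^{1/2}\cG|B|^{1/2}\|\lesssim1$, as required.
\end{proof}

For $\delta_0$ small we have $\rho\prec N^{-\sigma/4}$. Adding an independent copy of $\sqrt{2\eta}\,Y$ and the constant $2\eta m$, we see that Propositions \ref{P2} and \ref{P3} apply to
\[
H_*=H_0+\sqrt\kappa\,Y .
\]

\section{Removing the Cutoff}

Put $U=T^{-\alpha}u$. We have $\|u\|_{C^k}\prec Q^k$, so $\|U\|_\infty\prec T^{-1/3}$, and $g_T$ is overwhelmingly a metric. Its eigenfunctions satisfy $\Delta\phi_j=(\frac14+t_j^2)(1+U)\phi_j$. Equivalently $\tilde H\phi_j=E_j(1+U)\phi_j$, where
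\[
\tilde H=\frac{\Delta-(\frac14+T_0^2)(1+U)}{2T_0},\qquad E_j=\frac{t_j^2-T_0^2}{2T_0}.
\]
Extend $H_*$ by $H_0$ on $\mathcal H^\perp$. It is then obtained from $\tilde H$ by replacing $U$ with $\chi U\chi$.

Let $\chi_1,\chi_2$ be fixed smooth cutoffs in $\Delta/T^2$ with disjoint supports, one of them compact. Then $\chi_1u\chi_2=O(T^{-\infty})$ overwhelmingly, since each commutator with $u$ gains $Q/T$ in the semiclassical calculus \cite{Zw}. Away from $s=T_0$ we can invert $\Delta-\frac14-T_0^2$ and gain a factor $\|U\|_\infty$. Iterate this with nested cutoffs. It shows that every $\phi_j$ with $|E_j|\le1$, and every eigenvector of $H_*$ with eigenvalue in $[-1,1]$, is $O(T^{-\infty})$ outside $|s/T_0-1|\le1/10$. On such functions $\tilde H-H_*$ is negligible. Hence
\begin{equation}\label{quasi}
(H_*-E_j)\phi_j=O(E_j/T)\sqrt\kappa\,Y\phi_j+O(T^{-\infty}),
\end{equation}
where the factor $O(E_j/T)$ is a scalar.

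Complex conjugation turns $\Op(\psi)$ into an operator with symbol $\psi(x,-e)$, and $\phi_j$ is real. So, with $A$ formed from $\psi^\sym$,
\begin{equation}\label{omegaA}
\omega_j(\psi)=\sqrt N\,\langle A\phi_j,\phi_j\rangle+O(1/T).
\end{equation}

By Lemma \ref{L1} and its proof, $\|Y^\sharp\|\lesssim1$ and $\|K_0^{-1/2}G_*(i\kappa)\|\lesssim1$. By \eqref{quasi}, $\|(H_*-i\kappa)\phi_j\|\lesssim1$, so $\|K_0^{-1/2}\phi_j\|\lesssim1$. Therefore $\|G_*(i\kappa)Y\phi_j\|\lesssim1$. Applying $G_*(i\kappa)$ to \eqref{quasi} gives, for $T^{-2}\le d\le1$,
\begin{equation}\label{conc}
\|\phi_j-P_{[E_j-d,E_j+d]}\phi_j\|\lesssim\frac{|E_j|}{Td}+T^{-10}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $T_0$ run over a grid of polynomial size, so fine that each $t_j\in[T,2T]$ has $|E_j|\le1/(4N)$ for some $T_0$. Let $I$ be the interval of length $1/N$ centered at $0$. By \eqref{conc}, $\phi_j=P_I\phi_j+O^*(1/T)$. Now \eqref{omegaA} and Proposition \ref{P2}(ii) give $\omega_j(\psi)\prec T^{-1/2}$.
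\end{proof}

The $\phi_j$ are orthogonal for the weight $1+U$. So the same argument shows that an interval of length $1/T$ contains $\prec1$ of the $t_j$.

\begin{proof}[Proof of Theorem \ref{T2}]
Apply Proposition \ref{P3} with $\epsilon_0<\min(\epsilon/2,1/20)$. Let $J$ be the resulting interval, and suppose that the eigenvalues of $H_*$ in $2J$ are $N^{-1-\epsilon_0}$-separated. Take $d=N^{-1-\epsilon_0}/4$ in \eqref{conc}. Each $\phi_j$ with $E_j\in\frac32J$ is then within $T^{-3/4}$ of a unit eigenvector of $H_*$, whose eigenvalue is within $d$ of $E_j$. Different $\phi_j$ give different eigenvalues, as they are almost orthogonal.

Conversely, let $\mathbf e$ be an eigenvector of $H_*$ with eigenvalue $\lambda\in J$. Then $(1+U)^{1/2}\mathbf e$ is a quasimode of the self-adjoint operator $(1+U)^{-1/2}\tilde H(1+U)^{-1/2}$, with error $\prec|J|T^{-1/3}=o(d)$. The eigenvalues of this operator are the $E_j$. So the two spectra in $J$ correspond, apart from $O(1)$ points at the ends.

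For corresponding eigenvectors, \eqref{omegaA} gives
\[
\sqrt{t_j}\,\omega_j(\psi)=(2/|X|)^{1/2}\,N\langle A\mathbf e,\mathbf e\rangle+O(T^{-1/4}).
\]
Separation fails with probability at most a negative power of $N$. That event is negligible by Theorem \ref{T1} and the remark after its proof. Discarding one event of probability $O(T^{-\infty})$, we deduce from \eqref{mom} that
\[
\frac\pi{N|J|}\sum_{E_j\in J}\big(\sqrt{t_j}\,\omega_j(\psi)\big)^p\longrightarrow(2/|X|)^{p/2}\mu_p
\]
in $L^2$, uniformly in $T_0$. Since $2q=V^\sym(\psi,\psi)$, the right side is the $p$-th moment in the theorem.

Cover $I_T$, up to a negligible remainder, by disjoint windows $\{t:(t^2-T_0^2)/2T_0\in J\}$. Sum over the windows, using the triangle inequality in $L^2$, and divide by the case $p=0$.
\end{proof}

\appendix
\section{Radial kernels}

We prove Lemma \ref{L5}. Let $\varphi_s(r)$ be the spherical function of $\mathbb H$. Suppose that $F$ is supported in $T^{1/2}\le s\le4T$ and that $F^{(j)}\ll T^{O(1)-cj}$ for some $c>0$. By finite propagation speed, the kernel of $F(s)$ on $X$ is negligible beyond distance $T^{-c/2}$. At smaller distances $r$ it is, up to $O(T^{-\infty})$,
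\[
k(r)=\frac1{2\pi}\int_0^\infty F(s)\varphi_s(r)\,s\tanh(\pi s)\,ds .
\]
Conversely, a radial kernel $k$ of small support acts as the function $2\pi\int k(r)\varphi_s(r)\sinh r\,dr$ of $s$ \cite[Ch.~1]{Iw}.

We use the classical asymptotics of Legendre functions \cite{Ol}. For $r\le1$ we have $\varphi_s(r)=J_0(sr)+O(r^2)$, with $J_0$ the Bessel function, and $\partial_s^j\varphi_s(r)\ll r^j$. If also $sr\ge1$, then
\begin{equation}\label{sph}
\varphi_s(r)=\sum_\pm\frac{e^{\pm i(sr-\pi/4)}}{(2\pi s\sinh r)^{1/2}}\,(1+a_\pm),\qquad\partial_s^j\partial_r^la_\pm\ll s^{-1-j}r^{-1-l}.
\end{equation}

The covariance of $\nu^{-1/2}u$ is radial, equal to $c_u(r)\ll_BQ(1+Qr)^{-B}$, and it is negligible for $r>r_0$. Apart from the cutoffs $\chi$, the map $S$ multiplies kernels by $c_u$. This gives $S=J^*\mathbf cJ+O(T^{-\infty})$, with $\mathbf c(\p)=c_u(|\p|)\sinh|\p|/|\p|$.

\subsection{Proof of (a)}
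Let $k$ be the kernel of $\chi^2K_0$. This multiplier is a symbol of order $-1$ in $s-T_0$. By \eqref{sph},
\begin{equation}\label{kb}
k(r)\ll T(1+Tr)^{-1/2}\log T,
\end{equation}
and for $r\ge1/T$,
\[
k(r)=(T/r)^{1/2}\sum_\pm e^{\pm iT_0r}b_\pm(r),\qquad b_\pm^{(l)}(r)\ll r^{-l}\log T .
\]
The first two bounds in (a) follow from \eqref{kb} and Weyl's law. For $s\asymp T$ the multiplier of $c_uk$ is $\ll\log T\int|c_u(r)|\,dr\ll\log T$. So $S[K_0]\prec1$.

Let $\varrho_Z(x)=(\chi Z^\sharp\chi)(x,x)$. Then
\[
\E|\tr Y^\sharp Z|^2=\nu^{-1}Q^{-2}\|f(s/Q)\varrho_Z\|^2 .
\]
The map $Z\mapsto\varrho_Z$ composed with its adjoint has the radial kernel $k^2$. So it suffices to show that $\int k^2\varphi_s\sinh r\,dr\lesssim1$ for $s\asymp Q$. The range $r\ll r_0$ contributes $\lesssim Tr_0\lesssim1$. Beyond it the phases are $\pm sr$ and $(\pm s\pm2T_0)r$, and each integration by parts gains a factor $(Qr)^{-1}\ll\Lambda^{-1}$.

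\subsection{Proof of (b) and (c)}
Let $s_w=(T_0^2+2T_0w)^{1/2}=T_0+w+O^*(1/T)$. The kernel of $\chi^2M_w$ is
\[
k_w(r)=\int\frac{h(s)\,ds}{s-s_w},\qquad h(s)=\frac{T_0\,\chi(s/T)^2\varphi_s(r)\,s\tanh\pi s}{\pi(s+s_w)} .
\]
It also satisfies \eqref{kb}. For $r\le r_0$ we have $h^{(j)}\lesssim T^{1-j}$ for $j\le2$. By the Plemelj formula, $k_w(r)$ is then independent of $w$ up to $O^*(1)$, and
\[
\im k_w(r)=\tfrac12T_0\,\varphi_{T_0}(r)+O^*(1).
\]
Put $\Sigma(s)=2\pi\chi(s/T)^2\int_0^{r_0}c_uk_{i\kappa}\varphi_s\sinh r\,dr$. Then $S[M_w]=\Sigma+O^*(1/T)$, $\Sigma'\lesssim1/T$, and $m:=\re\Sigma(T_0)\ll\log T$.

Comparing $\varphi_s$ with $J_0$, the Euclidean Fourier transform of $\mathbf c$ is
\[
\hat{\mathbf c}(\xi)=\nu^{-1}Q^{-2}f(|\xi|/Q)^2+O^*(T^{-3}).
\]
The operator $\cF\mathbf c\cF^*$ has the fibrewise kernel $\frac{T_0}{2\pi}\hat{\mathbf c}(T_0(e-e'))$. By the definition of $\nu$ it equals $2\mathcal P+O^*(1/T)$. For the same reason
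\[
\im\Sigma(T_0)=\frac{T_0}2\int\mathbf c(\p)J_0(T_0|\p|)^2d\p+O^*(1/T)=1+O^*(1/T).
\]

Up to a negligible error, $\tr\chi^2M_w=|X|k_w(0)$. The trace of $(1-\chi^2)M_w$ is a real constant of size $O(T)$, plus $O^*(1)$. This gives the formula for $\tr M_w$ and defines $b$. The trace $\tr YM_w$ is negligible because $\int_Xu=0$.

Cauchy--Schwarz gives $\|\cF\|^2\ll Tr_0^2$. Write $y=\exp_x\p$ and $y'=\exp_{x'}\p'$. The kernel of $J^\sharp J^{\sharp*}$ is $k(d(x,x'))\,k(d(y,y'))$. By Schur's test and Cauchy--Schwarz, its norm is $\ll r_0^2\int k^2r\,dr\lesssim1/T$.

\subsection{Proof of (d)}
The kernel of $J(M_w\otimes M_{\bar w'})J^*$ is $k_w(r)\overline{k_{w'}(d(y,y'))}$, where $r=d(x,x')$. By the same Schur test, the range $r\le T^{-1/2}$ contributes $O^*(T^{-3/2})$. For larger $r$, \eqref{sph} and the residue at $s_w$ give
\[
k_w(r)=i\Big(\frac{T_0}{2\pi\sinh r}\Big)^{1/2}\Big(e^{i(T_0+w)r-i\pi/4}+O^*\Big(\frac1{Tr}\Big)\Big).
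\]
Write $(x',e')=\Phi_r(x,e)$. Then
\[
d(y,y')=r-\langle\p,e\rangle+\langle\p',e'\rangle+O(r_0^2/r).
\]
Up to an operator of norm $O^*(T^{-3/2})$, the kernel is therefore
\[
\frac{T_0}{2\pi\sinh r}\exp\big(i(w-\bar w')r+iT_0\langle\p,e\rangle-iT_0\langle\p',e'\rangle\big).
\]
We have $dx'=\sinh r\,dr\,de$, and the integral over $r$ can be extended to $(0,\infty)$ within the same error. The result is $\cF^*(-i(w-\bar w')-\cX)^{-1}\cF$.

For $M_w\otimes M_{w'}$ the same computation leaves the oscillating factor $e^{2iT_0r}$. Fix $\p,\p'$ in local frames, and restrict $r$ smoothly to a dyadic range. The amplitude has size $T/r$, and each derivative in $x$ or $x'$ costs $\Lambda^C/r$. After rescaling by $r$, the phase is $2T_0r$ times a function whose mixed Hessian has rank one.

An oscillatory integral operator with frequency $\mu$ and mixed Hessian of rank at least one has $L^2$ norm $O(\mu^{-1/2})$. The constant depends on a fixed number of derivatives of the amplitude \cite[Theorem 2.1.1]{So}. So our operator in $x,x'$ has norm $\lesssim(T/r)\,r^2\,(Tr)^{-1/2}\ll T^{1/2}$. Integration in $\p,\p'$ gives a further factor $r_0^2$, and the total is $O^*(T^{-3/2})$. \qed

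\end{document}
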